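\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ro}{\mathring{R}}

\title[Unstable Einstein metrics]{Unstable Einstein metrics \\ from convex tubes in closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 4$ we construct closed Einstein manifolds with negative scalar curvature that are linearly unstable. They are obtained by surgery along convex tubes in closed hyperbolic manifolds. The same construction gives closed four-manifolds that carry arbitrarily many unit volume Einstein metrics with distinct Einstein constants.
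\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to answer the question below. Throughout, closed manifolds are smooth, connected, and orientable.

\begin{quest} \label{main:quest}
Is every closed Einstein manifold with negative scalar curvature stable?
\end{quest}

The \emph{index} of a closed Einstein manifold is the number of negative eigenvalues of the Einstein operator $P=\nabla^*\nabla-2\Ro$ on transverse traceless symmetric 2-tensors. The metric is \emph{stable} if the index is zero, \emph{unstable} otherwise, and \emph{strictly stable} if all the eigenvalues are positive. An unstable metric is not a local maximum of the total scalar curvature among the metrics with the same volume and constant scalar curvature, see \cite[Chapter 4]{Be}.

When $n\leq 3$ the metric has constant curvature and the answer is yes. In general, Dai \cite{D} asked whether all closed Einstein manifolds with non-positive scalar curvature are stable, extending a problem of Kazdan -- Warner \cite{KW} on Ricci-flat manifolds. See also \cite{Kr}.

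Why should the sign of the scalar curvature matter? When it is positive instability is commonplace, and a product of two spheres is already an example. When it is negative, stability has been proved for negatively curved and locally symmetric metrics \cite{Ko, Be}, for K\"ahler -- Einstein metrics \cite{DWW}, and for four-manifolds with a chiral curvature condition \cite{FKS}. To the best of our knowledge, no closed unstable example was previously known in any dimension.

We show that the answer to Question \ref{main:quest} is negative for every $n\geq 4$.

\subsection*{Surgeries}
A \emph{surgery} along a framed simple closed curve in an $n$-manifold replaces its neighbourhood $S^1\times D^{n-1}$ with $D^2\times S^{n-2}$. From now on Einstein metrics are normalised so that $\Ric=-(n-1)g$, unless we say otherwise. Our main result is the following.

\begin{teo} \label{main:teo}
For every $n\geq 4$ and $m\geq 1$ there is a closed $n$-manifold $M$, obtained from a closed hyperbolic manifold by surgery along $m$ closed geodesics, that carries Einstein metrics $g_0,\ldots,g_m$ with $\Ric(g_j)=-(n-1)g_j$ such that:
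\begin{enumerate}
\item the metric $g_j$ has index at least $j$, while $g_0$ is strictly stable;
\item $\Vol(g_0)<\Vol(g_1)<\cdots<\Vol(g_m)$.
\end{enumerate}
All these metrics have holonomy ${\rm SO}(n)$.
\end{teo}

So the index is unbounded in each dimension, and stable and unstable metrics may live on the same manifold. The second assertion has two more consequences, which are most interesting in dimension four.

\begin{cor} \label{constants:cor}
For every $m$ there is a closed four-manifold with $m+1$ unit volume Einstein metrics whose Einstein constants are negative and pairwise distinct.
\end{cor}
\begin{proof}
After rescaling to unit volume, the Einstein constant of $g_j$ becomes $-3\Vol(g_j)^{1/2}$.
\end{proof}

This cannot be achieved with K\"ahler -- Einstein metrics, whose normalised volume in dimension four is determined by $2\chi+3\sigma$, where $\sigma$ is the signature. LeBrun \cite{L} calls \emph{supreme} an Einstein metric that realises the Yamabe invariant of the manifold, and shows that the K\"ahler -- Einstein metrics with negative scalar curvature on closed four-manifolds are supreme.

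\begin{cor} \label{Yamabe:cor}
There are closed Einstein four-manifolds with negative scalar curvature that are not supreme.
\end{cor}
\begin{proof}
A metric with constant negative scalar curvature minimises the Yamabe functional in its conformal class. Hence the class of $g_j$ has Yamabe constant $-12\Vol(g_j)^{1/2}$, which for $j\geq 1$ is smaller than that of $g_0$.
\end{proof}

\subsection*{Related work}
Martelli -- Riolo -- Slavich \cite{MRS} place a prescribed convex piece, in their case a plumbing, inside a closed hyperbolic manifold: they realise it as a compact manifold with right-angled corners, and then colour and mirror the facets. Our wide tubes around closed geodesics also arise by mirroring, along a geodesic boundary. To have enough freedom on the length of the geodesic, and to work in all dimensions, we cut the manifold to be mirrored out of an arithmetic one. This is the inbreeding of Agol \cite{Ag}, developed in \cite{BT, BHW, DH}, and we claim no novelty for that step.

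Einstein metrics were built from hyperbolic manifolds by Anderson \cite{An} and Bamler \cite{Ba} via Dehn filling, and by Fine -- Premoselli \cite{FP} and Hamenst\"adt -- J\"ackel \cite{HJ} via branched coverings. These authors glue in Riemannian black holes with flat or hyperbolic horizons. Our perturbation argument follows theirs; the use of an error that is small in $L^2$ is taken from \cite{FP}, where it is traced back to Tian.

We use instead the black holes with spherical horizon. Hawking -- Page \cite{HP} observed that there are two of them, a small one and a large one, with the same conformal boundary. The small one has a negative mode, found by Prestidge \cite{P} after that of Gross -- Perry -- Yaffe \cite{GPY} for the Schwarzschild metric. The kernel of the Einstein operator on these spaces was studied by Chru\'sciel -- Delay -- Klinger \cite{CDK}. We give direct proofs, valid for all $n\geq4$, of the spectral facts that we need. Our contribution is to transplant the instability and non-uniqueness of these non-compact models to closed manifolds.

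\subsection*{Outline of the construction}
For every small $\beta>0$ there are two black holes $B_-$ and $B_+$, both diffeomorphic to $\matR^2\times S^{n-2}$, that are asymptotic to the quotient of $\matH^n$ by a translation of length $\beta$. A test tensor shows that $P$ has a negative direction on $B_-$, and a Bochner argument shows that $P$ is positive on $B_+$. All the black holes belong to one analytic family, so the second fact forces $P$ to be invertible on $B_-$ too, except for a discrete set of values of $\beta$.

We choose $\beta$ outside this set, and build by mirroring a closed hyperbolic manifold $W$ with $m$ very wide tubes of length $\beta$. We replace $j$ tubes with copies of $B_-$ and the others with copies of $B_+$. The smooth manifold $M$ that we get does not depend on $j$. Its metric is almost Einstein and we perturb it to the Einstein metric $g_j$. Every small black hole contributes a negative direction.

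\subsection*{Further research}
Our method says nothing about the Ricci-flat case. We also do not know whether a closed unstable Einstein manifold with negative scalar curvature can be aspherical, or simply connected.

It would be natural to replace the tubes with other convex pieces, such as the plumbings of \cite{MRS}. One would need non-hyperbolic Einstein fillings of their conformal boundaries on which $P$ is invertible.

\section{Preliminaries}

\subsection{The Einstein operator} \label{operator:subsection}
We collect some standard facts, for which we refer to \cite[Chapters 1 and 12]{Be}. Let $g$ be a Riemannian metric on an $n$-manifold. Its curvature acts on symmetric 2-tensors by $(\Ro h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Ro g=\Ric$. We write $\Delta=\nabla^*\nabla$ on functions, $\delta$ for minus the divergence, and
$$P=\nabla^*\nabla-2\Ro, \qquad Q(h)=\int |\nabla h|^2-2\langle \Ro h,h\rangle .$$
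Let $h$ have compact support. If we expand $\int|\nabla_kh_{ij}-\nabla_ih_{kj}|^2+2|\delta h|^2\geq 0$, integrate by parts, and commute the derivatives, we get Koiso's inequality
\begin{equation} \label{Koiso:eqn}
\int|\nabla h|^2\ \geq\ \int \langle \Ro h,h\rangle-\langle \Ric\circ h,h\rangle.
\end{equation}
Therefore
\begin{equation} \label{lower:eqn}
Q(h)\ \geq\ -\int \langle \Ro h,h\rangle+\langle \Ric\circ h,h\rangle,
\end{equation}
where the minus sign applies to both terms. In constant curvature $-1$ we have $\Ro h=h-(\tr h)g$, so the right-hand side of (\ref{lower:eqn}) is at least $(n-2)\|h\|_{L^2}^2$.

\begin{lemma} \label{TT:lemma}
On a closed Einstein manifold with $\Ric=-(n-1)g$, the index is the largest dimension of a space of symmetric 2-tensors on which $Q$ is negative definite.
\end{lemma}
\begin{proof}
On an Einstein manifold the trace and the divergence intertwine the Lichnerowicz Laplacians. In our normalisation this reads
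$$\tr Ph=\big(\Delta+2(n-1)\big)\tr h, \qquad \delta Ph=(\nabla^*\nabla+n-1)\,\delta h.$$
Both operators on the right are positive. So an eigentensor of $P$ with negative eigenvalue has $\tr h=0$ and $\delta h=0$, and we conclude by the min-max principle.
\end{proof}

We will solve the Einstein equation in the Bianchi gauge, as in \cite{Bi, An}. Given a background metric $\bar g$, set $E=\Ric(\bar g)+(n-1)\bar g$ and
$$\Phi(g)=\Ric(g)+(n-1)g+\delta_g^*\Big(\delta_{\bar g}g+\frac12 d\tr_{\bar g}g\Big).$$
Then
\begin{equation} \label{linear:eqn}
\Phi(\bar g)=E, \qquad d\Phi_{\bar g}(h)=\frac12\big(P_{\bar g}h+E\circ h+h\circ E\big).
\end{equation}

\begin{lemma} \label{gauge:lemma}
On a closed manifold, a smooth metric $g$ with $\Phi(g)=0$ and negative definite Ricci tensor satisfies $\Ric(g)=-(n-1)g$.
\end{lemma}
\begin{proof}
Let $\xi=\delta_{\bar g}g+\frac12 d\tr_{\bar g}g$. The operator $2\delta_g+d\tr_g$ kills both $g$ and $\Ric(g)$, and sends $\delta_g^*\xi$ to $\nabla^*\nabla \xi-\Ric(\xi)$. The latter thus vanishes, and integrating it against $\xi$ we get $\xi=0$.
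\end{proof}

\subsection{Hyperbolic manifolds with corners and tubes} \label{corners:subsection}
Following \cite{MRS}, a \emph{hyperbolic manifold with right-angled corners} is locally modelled on the intersection of $n$ pairwise orthogonal half-spaces of $\matH^n$. Its boundary strata of codimension one are the \emph{facets}. A manifold with geodesic boundary is a special case.

Let $X$ be such a manifold, compact, connected and orientable, with embedded facets. Colour its facets using $k$ colours, so that distinct facets of the same colour are disjoint. Doubling along the facets of each colour in turn, we get a closed hyperbolic manifold made of $2^k$ copies of $X$, see \cite[Proposition 2.3]{MRS}.

Consider the quotient of $\matH^n$ by a translation of length $\beta$ with no rotational part. If $r$ is the hyperbolic sine of the distance from the closed geodesic and $g_S$ is the unit metric on $S^{n-2}$, its metric is
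\begin{equation} \label{metric:eqn}
\frac{dr^2}{V(r)}+V(r)\,dt^2+r^2g_S, \qquad t\in\matR/\beta\matZ,
\end{equation}
with $V(r)=r^2+1$. The convex subset $T_\beta(\rho)=\{r\leq\rho\}$ is the \emph{tube} of length $\beta$ and width $\rho$. It is the double of the half-tube $\{r\leq \rho,\ 0\leq t\leq \beta/2\}$ along its two totally geodesic \emph{ends} $t=0$ and $t=\beta/2$.

A \emph{bridge} in $X$ is an embedded isometric copy of a half-tube that meets $\partial X$ precisely in its ends, each of which lies in the interior of a facet. If these facets have the same colour, the $2^k$ copies of the bridge match in pairs and give $2^{k-1}$ disjoint tubes in the closed manifold.

\subsection{Black holes} \label{holes:subsection}
Let $V$ be any positive function in (\ref{metric:eqn}). Pick an orthonormal frame with $e_1,e_2$ parallel to $\partial_r,\partial_t$. The curvature operator is diagonal in the basis $e_k\wedge e_l$, and for distinct $i,j\geq 3$ the sectional curvatures are
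\begin{equation} \label{sectional:eqn}
K_{12}=-\frac{V''}2, \qquad K_{1i}=K_{2i}=-\frac{V'}{2r}, \qquad K_{ij}=\frac{1-V}{r^2}.
\end{equation}
The volume element is $r^{n-2}\,dr\,dt\,d{\rm vol}_S$, whatever $V$ is. We set $\omega=\Vol(S^{n-2})$.

For $a>0$ define
$$\mu(a)=a^{n-3}(1+a^2), \qquad V_a(r)=r^2+1-\mu(a) r^{3-n},$$
$$\beta(a)=\frac{4\pi}{V_a'(a)}=\frac{4\pi a}{(n-1)a^2+n-3}.$$
The function $V_a$ vanishes at $a$ and is positive for $r>a$. With $V=V_a$ and $\beta=\beta(a)$, the metric (\ref{metric:eqn}) extends smoothly at $r=a$, where the $t$-circles shrink to points. The result is a complete metric on $\matR^2\times S^{n-2}$, the (Riemannian Schwarzschild anti-de Sitter) \emph{black hole} $B_a$. The function $r$ is smooth on $B_a$, and so is the tensor $g_\perp=dr^2/V_a+V_a\,dt^2$.

We write $x=\mu(a) r^{1-n}$. Then (\ref{sectional:eqn}) becomes
$$K_{12}=-1+\frac{(n-2)(n-3)}2x, \qquad K_{1i}=-1-\frac{n-3}2x, \qquad K_{ij}=-1+x,$$
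so $B_a$ is Einstein with $\Ric=-(n-1)g$. It is asymptotic to the infinite tube of length $\beta(a)$. In particular it has \emph{bounded geometry}: the injectivity radius is bounded below, and the curvature and each of its covariant derivatives are bounded.

\begin{lemma} \label{eigen:lemma}
On $B_a$, the largest eigenvalue of $\Ro$ is $1+\frac{n(n-3)}2x$. The tensor $\zeta=ng_\perp-2g$ is a corresponding eigenvector. It has constant norm, and $|\nabla\zeta|^2=nV_ar^{-2}|\zeta|^2$.
\end{lemma}
\begin{proof}
We have $(\Ro h)_{kl}=-K_{kl}h_{kl}$ for $k\neq l$, and $(\Ro h)_{kk}=\sum_{l\neq k}K_{kl}h_{ll}$. So the eigenvalues are $-K_{12}$ and $-K_{ij}$ on the traceless tensors of the two factors, $-K_{1i}$ on the mixed tensors, $-(n-1)$ on $g$, and $K_{12}-2K_{1i}=1+\frac{n(n-3)}2x$ on $\zeta$. The last is the largest. Finally, $|\zeta|^2=2n(n-2)$, and $\nabla_{e_i}e_1=r^{-1}\sqrt{V_a}\,e_i$ for $i\geq3$ gives $|\nabla g_\perp|^2=2(n-2)V_ar^{-2}$.
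\end{proof}

Because of bounded geometry, the operator $P$ on $B_a$ is self-adjoint in $L^2$ with domain $H^2$. By (\ref{lower:eqn}) and Lemma \ref{eigen:lemma} we have $P\geq n-2-\frac{n(n-3)}2x$. Hence $P+f\geq 1$ for some compactly supported function $f$. Multiplication by $f$ is compact from $H^2$ to $L^2$, so $P\colon H^2\to L^2$ is Fredholm of index zero. We say that $B_a$ is \emph{non-degenerate} if this map is an isomorphism.

\section{The construction}
This section contains the proof of Theorem \ref{main:teo}. We fix $n\geq4$ and $m\geq 1$. The two kinds of pieces are prepared in Sections \ref{sec:B} and \ref{sec:W}, and glued in Section \ref{sec:M}. We solve the Einstein equation in Section \ref{sec:g}, and study the index and the volume of the solution in Sections \ref{sec:index} and \ref{sec:volume}.

\subsection{The black holes $B_-$ and $B_+$} \label{sec:B}
Small black holes have a negative direction.

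\begin{lemma} \label{small:lemma}
If $a^2<\frac{(n-3)(n+1)}{(n-1)(n+3)}$, there is a smooth compactly supported symmetric 2-tensor $h$ on $B_a$ with $Q(h)<0$.
\end{lemma}
\begin{proof}
Take $h=r^{-n}\zeta$, which lies in $H^1$. Using Lemma \ref{eigen:lemma} and $V_ar^{-2}=1+r^{-2}-x$, we get
\begin{align*}
\frac{Q(h)}{\beta(a)\,\omega\,|\zeta|^2}
&=\int_a^\infty\Big[(n^2+n)\frac{V_a}{r^2}-2-n(n-3)x\Big]r^{-n-2}\,dr\\
&=\int_a^\infty\Big[n^2+n-2+\frac{n^2+n}{r^2}-2n(n-1)x\Big]r^{-n-2}\,dr\\
&=a^{-n-3}\Big[\frac{n^2+n-2}{n+1}\,a^2+\frac{n^2+n}{n+3}-(n-1)(1+a^2)\Big]\\
&=a^{-n-3}\Big[\frac{n-1}{n+1}\,a^2-\frac{n-3}{n+3}\Big]\ <\ 0.
\end{align*}
We conclude by approximating $h$ in $H^1$ with compactly supported tensors.
\end{proof}

Large black holes have none.

\begin{lemma} \label{large:lemma}
If $a^2>(n-1)(n-3)$, there is $c>0$ such that $Q(h)\geq c\|h\|_{L^2}^2$ for all $h\in H^1(B_a)$. In particular $B_a$ is non-degenerate.
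\end{lemma}
\begin{proof}
We may suppose that $h$ is smooth with compact support. For every smooth positive function $\varphi$ and every compactly supported Lipschitz function $u$ we have
$$\int|\nabla u|^2-\frac{\Delta\varphi}{\varphi}u^2=\int\varphi^2|\nabla(u/\varphi)|^2\geq0.$$
We take $u=|h|$ and $\varphi=r^{1-n}$, for which
$$\Delta\varphi=-r^{2-n}\big(r^{n-2}V_a\varphi'\big)'=\Big[(n-1)^2x-\frac{2(n-1)}{r^2}\Big]\varphi.$$
Since $|\nabla h|\geq|\nabla|h||$, we obtain the first of the following inequalities. The second is (\ref{Koiso:eqn}).
\begin{align*}
\int|\nabla h|^2&\geq\int\Big[(n-1)^2x-\frac{2(n-1)}{r^2}\Big]|h|^2,\\
\int|\nabla h|^2&\geq\int(n-1)|h|^2+\langle\Ro h,h\rangle.
\end{align*}
We average them with weights $\frac{n-3}{n-1}$ and $\frac2{n-1}$, and then apply Lemma \ref{eigen:lemma}:
\begin{align*}
Q(h)&\geq\int\Big[(n-1)(n-3)x-\frac{2(n-3)}{r^2}+2\Big]|h|^2-\frac{2(n-2)}{n-1}\langle\Ro h,h\rangle\\
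&\geq\int\Big[\frac{n-3}{n-1}\,x+\frac2{n-1}-\frac{2(n-3)}{r^2}\Big]|h|^2.
\end{align*}
As $x>0$ and $r\geq a$, we may take $c=\frac2{n-1}-\frac{2(n-3)}{a^2}$.
\end{proof}

We now deduce the non-degeneracy of most small black holes from that of the large ones.

\begin{prop} \label{generic:prop}
The values of $a$ for which $B_a$ is degenerate have no accumulation point in $(0,\infty)$.
\end{prop}
\begin{proof}
In the coordinates $s=r/a\geq1$ and $\theta=2\pi t/\beta(a)$, the metric of $B_a$ is
$$g^a=\frac{a^2ds^2}{U_a}+\frac{\beta(a)^2}{4\pi^2}U_a\,d\theta^2+a^2s^2g_S, \qquad U_a(s)=a^2(s^2-s^{3-n})+1-s^{3-n}.$$
We identify all the $B_a$ with one copy of $\matR^2\times S^{n-2}$, taking $(\sqrt{s-1},\theta)$ as polar coordinates on $\matR^2$.

Fix $b>0$. We have $U_a/U_b=1+(a^2-b^2)w$, where $w=(s^2-s^{3-n})/U_b$ is smooth on $[1,\infty)$ and each $(s\partial_s)^kw$ is bounded. The three summands of $g^a$ are those of $g^b$ multiplied by
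$$f_1=\frac{a^2}{b^2}\frac{U_b}{U_a}, \qquad f_2=\frac{\beta(a)^2}{\beta(b)^2}\frac{U_a}{U_b}, \qquad f_3=\frac{a^2}{b^2}.$$
Since $U_a'(1)=4\pi a/\beta(a)$, we have $f_1=f_2$ at $s=1$. Therefore in the expression
$$g^a=f_2\,g^b_\perp+b^2\,\frac{f_1-f_2}{U_b}\,ds^2+f_3\,(g^b-g^b_\perp)$$
all the coefficients are smooth up to $s=1$. The formula makes sense for complex $a$ near $b$, and gives a holomorphic curve in the Banach space of tensors that are bounded in $C^2$ with respect to $g^b$.

The coefficients of $P$ are rational functions of the 2-jet of the metric. Hence for $a$ near $b$ the operators $P_a$ of $g^a$ form a real analytic family of Fredholm operators of index zero between the fixed spaces $H^2(g^b)$ and $L^2(g^b)$, which coincide with $H^2(g^a)$ and $L^2(g^a)$. By the analytic Fredholm theorem, either $P_a$ is non-invertible for all $a$ near $b$, or it is invertible for all $a\neq b$ near $b$.

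So the set of accumulation points of degenerate values is both open and closed in $(0,\infty)$. It contains no large $a$ by Lemma \ref{large:lemma}, and is therefore empty.
\end{proof}

For small $\beta>0$ the equation $\beta(a)=\beta$ has two solutions $a_-<a_+$. They are strictly monotone continuous functions of $\beta$, and tend to $0$ and $\infty$ as $\beta\to0$. We fix $\beta_0>0$ such that for all $\beta<\beta_0$ Lemma \ref{small:lemma} applies to $B_-=B_{a_-}$ and Lemma \ref{large:lemma} applies to $B_+=B_{a_+}$. Note that $a_-<1<a_+$.

\subsection{The closed hyperbolic manifold $W$} \label{sec:W}
We need tubes of fixed length and arbitrarily large width.

\begin{prop} \label{tubes:prop}
For every $\beta$ in a dense subset of $(0,\infty)$ there is $\iota>0$ with the following property. For every $\rho>0$ there is a closed hyperbolic $n$-manifold $W$, with injectivity radius at least $\iota$, that contains $m$ disjoint copies of $T_\beta(\rho)$.
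\end{prop}
\begin{proof}
Let $\tau=(1+\sqrt5)/2$, and equip $L=\matZ[\tau]^{n+1}$ with the form
$$(u,v)=-\tau u_0v_0+u_1v_1+\cdots+u_nv_n.$$
It has signature $(n,1)$ and its Galois conjugate is positive definite. It is a classical fact that the isometries of $L$ preserving the upper sheet $\matH^n$ form a cocompact lattice $\Gamma$. For $N\geq3$ the principal congruence subgroup $\Gamma(N)$ is torsion-free and preserves the orientation.

A vector $u\in L$ with $(u,u)>0$ determines a hyperplane $H_u$. Such hyperplanes are dense among all hyperplanes. So for a dense set of $\beta$ there are $b,c\in L$ such that $H_b$ and $H_c$ are at distance $\beta/2$. We fix them. Let $D\subset \matH^n$ be the half-tube of width $\rho$ around their common perpendicular, with ends in $H_b$ and $H_c$, and pick $d>\operatorname{diam}D$.

Let $u,v\in\{b,c\}$ and $\gamma\in\Gamma$, and suppose that $H_u$ and $\gamma H_v$ are at distance at most $d$. Then the algebraic integer $(u,\gamma v)$ is bounded in terms of $d$, and its Galois conjugate is bounded by the Cauchy -- Schwarz inequality. It thus belongs to a finite set, which contains $(u,v)$. We choose $N\geq 3$ so that the elements of this set are distinct modulo $N$. If moreover $\gamma\in\Gamma(N)$, we get
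$$(u,\gamma v)=(u,v).$$
When $u=v$ this says that $\gamma v-v$ is isotropic, so $\gamma v=v$ because the conjugate form is definite. When $u\neq v$ it says that the distance is exactly $\beta/2$.

Call \emph{walls} the $\Gamma(N)$-translates of $H_b$ and $H_c$. We have shown that distinct walls are at distance at least $\beta/2$, and at distance greater than $d$ if they lie in the same orbit. So $D$ meets no walls other than $H_b$ and $H_c$. If $\gamma\in\Gamma(N)$ and $\gamma D$ meets $D$, then $\gamma$ fixes $b$ and $c$, hence fixes their common perpendicular pointwise, and is trivial.

Cut the closed manifold $\matH^n/\Gamma(N)$ along the images of the walls. One of the components is a compact manifold with geodesic boundary that contains $D$ as a bridge. Its fundamental group is infinite and residually finite, so it has a connected finite cover $X$ of degree at least $m$. This contains $m$ disjoint bridges. We give all the facets of $X$ the same colour and mirror, as in Section \ref{corners:subsection}. The resulting closed manifold $W$ contains $m$ disjoint copies of $T_\beta(\rho)$.

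A closed geodesic of $W$ that lies in one copy of $X$ is at least as long as the shortest translation length of a hyperbolic element of $\Gamma$, which is positive. Any other closed geodesic contains an arc that lifts to a segment joining two distinct walls, so it has length at least $\beta/2$. This gives $\iota$.
\end{proof}

By Propositions \ref{generic:prop} and \ref{tubes:prop} we can fix, for the rest of the proof, a length $\beta<\beta_0$ in the dense subset such that both $B_-$ and $B_+$ are non-degenerate.

\begin{rem}
When $n=4$ one can also get wide tubes from the right-angled 120-cells used in \cite{MRS}. Take a half-tube around an edge of their tessellation of $\matH^4$, and intersect all the half-spaces of the tessellation that contain a slightly wider one. This is a compact right-angled polytope with a bridge, ready to be coloured and mirrored. The length is then forced to be $\beta=2\operatorname{arccosh}\tau$. Proposition \ref{generic:prop} does not decide whether $B_-$ is non-degenerate for this one value, and one would need the finer analysis of \cite{CDK}. This is why we let $\beta$ vary.
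\end{rem}

\subsection{The manifold $M$ and the metric $\bar g$} \label{sec:M}
Let $\rho$ be large, and let $W$ be given by Proposition \ref{tubes:prop}, with $m$ disjoint tubes $T_\beta(3\rho)$. Choose $j\in\{0,\ldots,m\}$, and set $a_i=a_-$ for $1\leq i\leq j$ and $a_i=a_+$ for $j<i\leq m$.

Fix a smooth function $\psi\colon\matR\to[0,1]$ that equals 1 on $(-\infty,1]$ and 0 on $[2,\infty)$. We replace the $i$-th tube with the region $\{r\leq3\rho\}$ of $B_{a_i}$, matching the coordinates on the boundary. On this region we put the metric (\ref{metric:eqn}) with
\begin{equation} \label{cutoff:eqn}
V(r)=r^2+1-\psi(r/\rho)\,\mu(a_i)\,r^{3-n}.
\end{equation}
This is the metric of $B_{a_i}$ for $r\leq\rho$, and that of the tube for $r\geq2\rho$. We get a smooth metric $\bar g$ on a closed manifold $M$. The manifold $M$ is the result of surgery along the cores of the tubes, with their parallel framings, so it does not depend on $j$.

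In what follows the positive constants $C$ and $c$, and those implied by $O(\cdot)$, depend only on $n,m,\beta,\iota,\psi$. They do not depend on $\rho$ or on $W$.

On the \emph{necks} $\rho\leq r\leq2\rho$ the metric $\bar g$ differs from the hyperbolic one by $O(\rho^{1-n})$ in $C^k$, for each fixed $k$, because the unit radial field is comparable to $r\partial_r$. Hence the manifolds $(M,\bar g)$ have uniformly bounded geometry. The error $E=\Ric(\bar g)+(n-1)\bar g$ is supported in the necks, whose volume is $O(\rho^{n-1})$. Therefore
\begin{equation} \label{error:eqn}
\|E\|_{C^1}=O(\rho^{1-n}), \qquad \|E\|_{L^2}=O\big(\rho^{(1-n)/2}\big).
\end{equation}

\begin{lemma} \label{gap:lemma}
If $\rho$ is large enough, every smooth symmetric 2-tensor $h$ on $(M,\bar g)$ satisfies $\|h\|_{H^2}\leq C\|Ph\|_{L^2}$. If $j=0$ it also satisfies $Q(h)\geq c\|h\|_{H^1}^2$.
\end{lemma}
\begin{proof}
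Choose smooth functions $\eta_0,\eta_1$ on $M$ with $\eta_0^2+\eta_1^2=1$, such that $\eta_1$ equals 1 on the regions $r\leq\sqrt\rho$ and vanishes outside the regions $r<\rho$. We take them to be fixed functions of $\log r/\log\rho$, so their first and second covariant derivatives are $O(1/\log\rho)$.

The tensor $\eta_1h$ is supported where $\bar g$ is the metric of one of the two non-degenerate black holes. Hence $\|\eta_1h\|_{L^2}\leq C\|P(\eta_1h)\|_{L^2}$.

On the support of $\eta_0$, the curvature tensor differs from that of constant curvature $-1$ by $O(\rho^{(1-n)/2})$. Since $n-2>1$, for large $\rho$ the inequality (\ref{lower:eqn}) gives $Q(\eta_0h)\geq\|\eta_0h\|_{L^2}^2$, and so $\|\eta_0h\|_{L^2}\leq\|P(\eta_0h)\|_{L^2}$.

Commuting $P$ with $\eta_0$ and $\eta_1$ we find
$$\|h\|_{L^2}\leq\|\eta_0h\|_{L^2}+\|\eta_1h\|_{L^2}\leq C\|Ph\|_{L^2}+\frac C{\log\rho}\|h\|_{H^1}.$$
Uniformly bounded geometry gives the elliptic estimate $\|h\|_{H^2}\leq C(\|Ph\|_{L^2}+\|h\|_{L^2})$. For large $\rho$ the term $\|h\|_{H^1}$ can be absorbed, and the first assertion follows.

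If $j=0$, we use the identity
$$Q(h)=Q(\eta_0h)+Q(\eta_1h)-\int\big(|\nabla\eta_0|^2+|\nabla\eta_1|^2\big)|h|^2$$
and Lemma \ref{large:lemma} to get $Q(h)\geq c\|h\|_{L^2}^2$ for large $\rho$. Together with $Q(h)\geq\|\nabla h\|_{L^2}^2-C\|h\|_{L^2}^2$, this proves the second assertion.
\end{proof}

\subsection{The Einstein metric $g_j$} \label{sec:g}
We can now remove the error. We use the following norms, taken with respect to $\bar g$:
$$\|h\|_{\mathcal X}=\|h\|_{C^{2,1/2}}+\|h\|_{H^2}, \qquad \|f\|_{\mathcal Y}=\|f\|_{C^{0,1/2}}+\|f\|_{L^2}.$$
Here $\mathcal X$ and $\mathcal Y$ are the Banach spaces of symmetric 2-tensors on $M$ of H\"older class $C^{2,1/2}$ and $C^{0,1/2}$.

\begin{prop} \label{Einstein:prop}
If $\rho$ is large enough, there is a smooth metric $g_j=\bar g+h$ on $M$ with $\Ric(g_j)=-(n-1)g_j$ and $\|h\|_{\mathcal X}=O(\rho^{(1-n)/2})$.
\end{prop}
\begin{proof}
The operator $P$ of $\bar g$ is elliptic and self-adjoint, and it is injective by Lemma \ref{gap:lemma}. So it is an isomorphism $\mathcal X\to\mathcal Y$. The interior Schauder estimates on balls of a fixed radius give
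$$\|h\|_{C^{2,1/2}}\leq C\big(\|Ph\|_{C^{0,1/2}}+\|h\|_{L^2}\big).$$
With Lemma \ref{gap:lemma}, this shows that $\|P^{-1}\|\leq C$. By (\ref{linear:eqn}) and (\ref{error:eqn}), the operator $A=d\Phi_{\bar g}$ differs from $\frac12P$ by $O(\rho^{1-n})$ in norm. Hence for large $\rho$ it is invertible, with $\|A^{-1}\|\leq C$.

Write $\Phi(\bar g+h)=E+Ah+F(h)$. At each point $F(h)$ is a smooth function of $h,\nabla h,\nabla^2h$ that vanishes to second order at zero, with uniformly bounded coefficients. Since
$$\|uv\|_{C^{0,1/2}}\leq C\|u\|_{C^{0,1/2}}\|v\|_{C^{0,1/2}}, \qquad \|uv\|_{L^2}\leq\|u\|_{C^0}\|v\|_{L^2},$$
for $h,h'$ in a ball of $\mathcal X$ of fixed small radius about zero we have
$$\|F(h)-F(h')\|_{\mathcal Y}\leq C\big(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\big)\|h-h'\|_{\mathcal X}.$$
By (\ref{error:eqn}) we have $\|E\|_{\mathcal Y}=O(\rho^{(1-n)/2})$. So for large $\rho$ the map $h\mapsto-A^{-1}(E+F(h))$ is a contraction of the closed ball of radius $2\|A^{-1}\|\,\|E\|_{\mathcal Y}$.

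Its fixed point $h$ solves $\Phi(\bar g+h)=0$, and is smooth by elliptic regularity. The Ricci tensor of $\bar g+h$ is negative definite, because $E$ is small in $C^0$ and $h$ is small in $C^2$. We conclude by Lemma \ref{gauge:lemma}.
\end{proof}

Outside the modified tubes, the curvature operator of $g_j$ is close to that of $\matH^n$ and hence invertible. By the Ambrose -- Singer theorem the holonomy of $g_j$ is ${\rm SO}(n)$.

\subsection{The index} \label{sec:index}
Fix a tensor on $B_-$ as in Lemma \ref{small:lemma}. For large $\rho$ its support lies in $\{r<\rho\}$, so we get $j$ copies $h_1,\ldots,h_j$ of it on $M$, with disjoint supports. On each support, $g_j$ converges in $C^2$ to the metric of $B_-$ as $\rho\to\infty$. Therefore $Q_{g_j}(h_i)<0$ for large $\rho$, and $Q_{g_j}$ is negative definite on the span of $h_1,\ldots,h_j$. By Lemma \ref{TT:lemma}, the index of $g_j$ is at least $j$.

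For $j=0$ and every symmetric 2-tensor $k$ we have
$$|Q_{g_0}(k)-Q_{\bar g}(k)|\leq C\|g_0-\bar g\|_{C^2}\|k\|_{H^1}^2.$$
Lemma \ref{gap:lemma} then shows that $Q_{g_0}$ is positive definite for large $\rho$, so $g_0$ is strictly stable. This proves part (1) of Theorem \ref{main:teo}.

\subsection{Volume estimates} \label{sec:volume}
It remains to compare the volumes. The perturbation $h$ need not be small in $L^1$, so we cannot simply replace $g_j$ with $\bar g$. We use instead the Einstein -- Hilbert action
$$S(g)=\int_M\big(\scal_g+(n-1)(n-2)\big)\,d{\rm vol}_g,$$
which is almost stationary at $\bar g$.

\begin{prop} \label{volume:prop}
As $\rho\to\infty$ we have
$$\Vol(g_j)=\Vol(W)+\frac{\beta\omega}{2(n-1)}\sum_{i=1}^ma_i^{n-3}(1-a_i^2)+O(\rho^{1-n}).$$
\end{prop}
\begin{proof}
With $E_g=\Ric(g)+(n-1)g$, the first variation of $S$ is
$$dS_g(h)=-\int_M\Big\langle E_g-\frac12(\tr E_g)g,\ h\Big\rangle\,d{\rm vol}_g.$$
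On the segment from $\bar g$ to $g_j=\bar g+h$ we have $\|E_g\|_{L^2}\leq C(\|E\|_{L^2}+\|h\|_{H^2})$. So (\ref{error:eqn}) and Proposition \ref{Einstein:prop} give
\begin{equation} \label{action:eqn}
-2(n-1)\Vol(g_j)=S(g_j)=S(\bar g)+O(\rho^{1-n}).
\end{equation}

We compute $S(\bar g)$ exactly. The volume element of (\ref{metric:eqn}) does not depend on $V$, and in the $i$-th piece $r$ starts from $a_i$ instead of $0$. Thus
$$\Vol(\bar g)=\Vol(W)-\frac{\beta\omega}{n-1}\sum_ia_i^{n-1}.$$
By (\ref{sectional:eqn}), the scalar curvature of (\ref{metric:eqn}) is $-r^{2-n}(r^{n-2}V)''+(n-2)(n-3)r^{-2}$. For $V$ as in (\ref{cutoff:eqn}) this gives
$$\scal_{\bar g}+n(n-1)=\mu(a_i)\,r^{2-n}\big(r\psi(r/\rho)\big)''.$$
The derivative of $r\psi(r/\rho)$ is 1 at $r=\rho$ and 0 at $r=2\rho$, so the integral of this function over the $i$-th neck is $-\beta\omega\mu(a_i)$. Therefore
$$S(\bar g)=-2(n-1)\Vol(\bar g)-\beta\omega\sum_i\mu(a_i).$$
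We substitute in (\ref{action:eqn}) and use $\mu(a)-2a^{n-1}=a^{n-3}(1-a^2)$.
\end{proof}

Up to a constant factor, the contribution of each black hole is the action computed by Hawking -- Page \cite{HP} for $n=4$.

We use the same $\rho$ and $W$ for all $j=0,\ldots,m$. By Proposition \ref{volume:prop}, the difference $\Vol(g_{j+1})-\Vol(g_j)$ tends to
$$\frac{\beta\omega}{2(n-1)}\Big[a_-^{n-3}(1-a_-^2)+a_+^{n-3}(a_+^2-1)\Big]$$
as $\rho\to\infty$. This number is positive because $a_-<1<a_+$. So part (2) also holds for large $\rho$, and Theorem \ref{main:teo} is proved.

\end{document}
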